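# An inverse theorem for pairwise-connected correlations of every arity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let μ be a pairwise-connected distribution on a product of k finite alphabets. We prove that if bounded functions have non-negligible k-wise correlation under $\mu^{\otimes n}$, then each of them correlates with a low-degree function times a nilsequence of degree k−2. All bounds are independent of n, and the degree is optimal. This gives a qualitative answer, for every k, to the general inverse question of the Bhangale–Khot–Minzer programme on satisfiable CSPs. A general answer was previously known only for k ≤ 3.

## 1. Introduction

Let μ be a distribution on $\Sigma_1\times\dots\times\Sigma_k$, where each $\Sigma_i$ is finite and is the support of the i-th marginal. Coordinates i and j are *connected* if the support of their joint marginal is a connected bipartite graph. If this holds for all $i\ne j$, then μ is *pairwise-connected*.

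Minzer's survey [Min, Question 2.6] asks what structure 1-bounded functions $f_i:\Sigma_i^n\to\mathbb C$ must have if μ is pairwise-connected and

$$\Big|\mathbb E_{(x_1,\dots,x_k)\sim\mu^{\otimes n}}\,f_1(x_1)\cdots f_k(x_k)\Big|\ge\varepsilon. \tag{1}$$

This question underlies linearity testing in the 1% regime, dictatorship tests for satisfiable CSPs, and problems on restricted progressions.

### Previous results

- Mossel [Mos] obtained correlation with a low-degree function when the support of μ is connected under single-coordinate changes. Bhangale, Khot, Liu and Minzer [BKLM7] extended this to every μ with no Abelian embedding.
- For k = 3, Bhangale, Khot and Minzer [BKM] treated distributions with no embedding into ℤ, and [BKLM6] treated all pairwise-connected distributions. The conclusion is correlation with a low-degree function times a product function. The same holds for larger k if the marginal on k−1 coordinates has no Abelian embedding [BKLM7].
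- Khot and Mittal [KM], building on [BKM], obtained a low-degree function times a parity for k-query biased linearity tests that contain the BLR test. They also determined when the low-degree factor can be removed.
- For uniform measures on linear patterns in a fixed abelian group, the inverse theorems for the Gowers norms apply [TZ, JST].

The first three items involve only phases of degree at most one. The last requires a group structure and an invariant measure. General k-ary distributions with Abelian embeddings are left open in [BKLM7, Min].

### New results

A function on $\Sigma^n$ with values in an abelian group has *degree at most d* if it is a sum of functions of at most d coordinates each.

A *filtered nilmanifold of degree s* is a quotient $G/\Gamma$ of a Lie group G, not necessarily connected. It comes with closed subgroups $G=G_0=G_1\supseteq\dots\supseteq G_{s+1}=\{1\}$ satisfying $[G_i,G_j]\subseteq G_{i+j}$. The subgroup Γ is discrete, and each $\Gamma\cap G_i$ is cocompact in $G_i$. A *polynomial map* $g:\Sigma^n\to G$ has the form

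$$g(x)=\prod_{S\subseteq[n],\ |S|\le s}g_S(x_S),\qquad g_S:\Sigma^S\to G_{|S|},\tag{2}$$

with the sets ordered by size and then lexicographically. For continuous F, the function $F(g(x)\Gamma)$ is a *nilsequence of degree s*. The basic example is $e(P)=e^{2\pi iP}$ with $P:\Sigma^n\to\mathbb R/\mathbb Z$ of degree at most s.

**Theorem 1.** Let $k\ge2$, and suppose coordinate 1 of μ is connected to every other coordinate. For every $\varepsilon>0$ there are $c>0$, an integer d, a filtered nilmanifold $G/\Gamma$ of degree k−2, and a finite set $\mathcal F$ of 1-bounded continuous functions on it, with the following property.

For every n and all 1-bounded $f_1,\dots,f_k$ satisfying (1), there are $F\in\mathcal F$, a polynomial map g, and $L:\Sigma_1^n\to\mathbb C$ of degree at most d with $\|L\|_2\le1$, such that
$$|\langle f_1,\ L\cdot F(g\Gamma)\rangle|\ge c .$$

If μ is pairwise-connected, this applies to every $f_i$. For k = 3 the group G is abelian, and expanding F into characters recovers the form of the conclusion in [BKLM6]. For Boolean alphabets with non-constant coordinates, pairwise-connectedness says only that no two queries are always equal or always complementary. So Theorem 1 covers every such product test in the 1% regime, for any bias and any number of queries.

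Theorem 1 follows from an inverse theorem for a substitute for the Gowers norms that needs no group. Fix a fully supported distribution ν on a finite set Σ. For a finite set V, give $\Sigma^V$ the product measure.

Given $x,y\in\Sigma^V$ and disjoint subsets $I=(I_1,\dots,I_m)$ of V, define the *box* $(x^\omega)_{\omega\in\{0,1\}^m}$ by letting $x^\omega$ equal y on $\bigcup_{\omega_i=1}I_i$ and x elsewhere. Write $I\sim(\beta_1,\dots,\beta_m)$ if each element of V independently joins $I_i$ with probability $\beta_i$, and joins no set with the remaining probability. Write $I\sim\beta$ if all these *densities* equal β. With $\mathcal C$ denoting complex conjugation and x, y independent, put

$$\Lambda_I(f)=\mathbb E_{x,y}\prod_\omega\mathcal C^{|\omega|}f(x^\omega),\qquad \|f\|_{m,\beta}^{2^m}=\mathbb E_{I\sim\beta}\Lambda_I(f).$$

The case m = 2, β = 1/2 is the swap norm of [BKLM6].

**Theorem 2.** Let $s\ge0$, $0<\beta\le1/(s+1)$ and $\varepsilon>0$. Every 1-bounded $f:\Sigma^n\to\mathbb C$ with $\|f\|_{s+1,\beta}\ge\varepsilon$ satisfies the conclusion of Theorem 1 with a nilmanifold of degree s. The data $c,d,G/\Gamma,\mathcal F$ depend only on $\nu,s,\beta,\varepsilon$.

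Section 8 proves a converse, shows that the degree k−2 is optimal, and deduces a decomposition theorem. The proof uses compactness, so it gives no explicit bounds. It also does not identify the nilmanifold in terms of the Abelian embeddings of μ.

### Outline

Section 3 reduces Theorem 1 to Theorem 2. Section 4 proves a stability theorem in the 99% regime. Section 5 shows that sparse random restrictions of f generate a cubic coupling in the sense of Candela and Szegedy. Their structure theorem, together with stability, gives a nilsequence on each of many restrictions. Sections 6 and 7 glue the top-degree parts of these nilsequences into one global nilsequence, and induction on s finishes the proof.

## 2. Preliminaries

Let $\alpha=\min_a\nu(a)$. The operator $E_U$ averages over $x_U$. We write $f=\sum_Sf^{=S}$ for the Efron–Stein decomposition. For $w\in\Sigma^{V\setminus J}$, put $f_{J,w}(x)=f(x_J,w)$. Its box norms are the same whether it is regarded as a function on $\Sigma^J$ or on $\Sigma^V$.

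A pair $(x,x')$ is *ρ-correlated* if each coordinate is kept with probability ρ and resampled otherwise. By hypercontractivity [OD, Chapter 10], for $\rho<1$ there is $\kappa=\kappa(\rho,\nu)>0$ with
$$\Pr[x\in B,\ x'\in B]\le\Pr[B]^{1+\kappa}\quad\text{for all }B\subseteq\Sigma^V.\tag{3}$$

### Boxes

**(B1)** We have $\Lambda_I(f)=\mathbb E|E_{I_m}\Delta|^2$, where $\Delta=\prod_{\omega\in\{0,1\}^{m-1}}\mathcal C^{|\omega|}f(x^\omega)$. So $\Lambda_I(f)\ge0$, even after fixing the coordinates outside $\bigcup I_i$. By symmetry, $\Lambda_I(f)$ does not increase when any $I_i$ is enlarged. In particular, $\|f\|_{m,\beta}$ is nonincreasing in β.

**(B2)** If each $c_i$ is 1-bounded and does not depend on $x_{I_i}$, then $|\mathbb E fc_1\cdots c_m|^{2^m}\le\Lambda_I(f)$. This is m applications of Cauchy–Schwarz.

**(B3)** We have $\mathbb E_w\|f_{J,w}\|_{m,\beta}^{2^m}=\mathbb E_{I\sim\beta}\Lambda_{(I_1\cap J,\dots,I_m\cap J)}(f)$. This is at least $\|f\|_{m,\beta}^{2^m}$, and its average over $J\sim\delta$ is $\|f\|_{m,\beta\delta}^{2^m}$.

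### Nilspaces

In this paper, *nilspace* means compact finite-rank nilspace. We use the following standard facts [ACS, Can].

**(N1)** A nilspace X is a compact metric space with closed sets of *cubes* $C^m(X)\subseteq X^{\{0,1\}^m}$. Cubes are preserved by composition with *cube morphisms*, the maps between discrete cubes whose output coordinates have the form $0$, $1$, $\omega_i$ or $1-\omega_i$. If X is *s-step*, each vertex of an (s+1)-cube is determined by the others. A 0-step nilspace is a point.

**(N2)** An s-step nilspace X with $s\ge1$ has a continuous projection $\pi:X\to X^-$ onto an (s−1)-step nilspace, and π maps cubes onto cubes. The fibres are the orbits of a free continuous action of a compact abelian Lie group A. If c is a cube and $a:\{0,1\}^m\to A$, then $c+a$ is a cube exactly when a has degree at most s. For m = s+1, this means $\sum_\omega(-1)^{|\omega|}a(\omega)=0$.

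**(N3)** Products of s-step nilspaces are s-step nilspaces, with the product action in (N2). There are countably many nilspaces up to isomorphism.

**(N4)** A filtered nilmanifold of degree s is an s-step nilspace. Its cubes are the maps $u\mapsto\big(\prod_Tg_T^{u_T}\big)\Gamma$, where $u_T=\prod_{i\in T}u_i$ and $g_T\in G_{|T|}$. The product may be taken in any fixed order extending inclusion [GMV, Appendix A]. Every s-step nilspace is the image of such a nilmanifold under a continuous map taking cubes onto cubes [CGS, Theorem 1.4].

Define $\iota:\Sigma^V\to\{0,1\}^{V\times\Sigma}$ by $\iota(x)_{v,a}=1[x_v=a]$. Call $q:\Sigma^V\to X$ *polynomial* if $q=Q\circ\iota$ for some cube Q. By (N1), polynomial maps send boxes to cubes, and they remain polynomial when variables are fixed or dummy variables are added. By (N2), they lift from $X^-$ to X, and they remain polynomial on adding an A-valued function of degree at most s. By (N4), polynomial maps into $G/\Gamma$ are exactly the maps $g\Gamma$ with g as in (2).

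A *cubic coupling* on a compact metric space Ω is a sequence of Borel probability measures $\lambda^m$ on $\Omega^{\{0,1\}^m}$, $m\ge0$, satisfying three axioms.

1. Every injective cube morphism $\{0,1\}^m\to\{0,1\}^{m'}$ carries $\lambda^{m'}$ to $\lambda^m$.
2. $\lambda^1=\lambda^0\times\lambda^0$.
3. The restrictions to two adjacent faces of codimension one are conditionally independent given the restriction to their intersection.

**Theorem A** (Candela–Szegedy). Let $(\lambda^m)$ be a cubic coupling, and let u be a bounded Borel function with $\int\prod_\omega\mathcal C^{|\omega|}u(c(\omega))\,d\lambda^{s+1}(c)\ne0$. Then there are an s-step nilspace X, a Borel map $\gamma:\Omega\to X$ and $F\in C(X)$ such that:

- for every m, $\gamma\circ c$ is a cube for $\lambda^m$-almost every c;
- $\int u\,\overline{F\circ\gamma}\,d\lambda^0\ne0$.

Indeed, [CS, Theorem 4.2] gives such a map γ into a compact s-step nilspace, possibly of infinite rank, over which $\lambda^{s+1}$ is relatively independent. Hence $\mathbb E[u\mid\gamma]\neq0$. The inverse limit theorem [ACS, Theorem 4] then allows us to pass to a factor of finite rank.

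## 3. Box norms control correlations

The next proof uses the path trick of [BKM].

**Proposition 3.** Let μ be as in Theorem 1, with first marginal ν. There are $\beta,C>0$, depending only on μ, such that (1) implies $\|f_1\|_{k-1,\beta}\ge\varepsilon^C$.

*Proof.* For $j\ge2$, join two letters of $\Sigma_1$ if they occur with a common letter of $\Sigma_j$. Call j *linked* if this graph is connected. Call j *free* if a single letter $b_j\in\Sigma_j$ occurs with every letter of $\Sigma_1$. Initially every j is linked. We make each j free in turn, without changing ν or $f_1$.

Consider the $L^2$ contraction
$$(Rh)(x_1)=\mathbb E\Big[h(x_j)\prod_{i\ne1,j}f_i(x_i)\ \Big|\ x_1\Big].$$
By (1), $\|R^*\bar f_1\|_2\ge\varepsilon$. With $r=|\Sigma_1|$, the spectral theorem and Jensen's inequality give $\langle(RR^*)^r\bar f_1,\bar f_1\rangle\ge\varepsilon^{2r}$.

Let $Z^1\sim\mu$. Obtain $Z^{a+1}$ by resampling $Z^a$ from μ, conditionally on coordinate j for odd a and on coordinate 1 for even a. Expanding the last inner product gives a k-wise correlation of 1-bounded functions, the first of which is $f_1$. The new distribution has first coordinate $Z^1_1$, j-th coordinate $Z^{2r}_1$, and i-th coordinate $(Z^1_i,\dots,Z^{2r}_i)$ for the other i.

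Since j was linked, $(Z^1_1,Z_1^{2r})$ has full support, so j is now free. Constant chains have positive probability, so the other coordinates remain linked, and remain free if they were free.

Now assume every j is free. For each $j\ge2$, choose a distribution $\mu^{(j)}$ on the support of μ with first marginal ν and with j-th coordinate constantly $b_j$. For small β, write
$$\mu=\beta\sum_{j=2}^k\mu^{(j)}+(1-(k-1)\beta)\mu^{(0)}.$$
Then $\mu^{(0)}$ is a distribution with first marginal ν.

Let $I_j$ be the set of positions sampled from $\mu^{(j)}$. At each position, generate the tuple from its first entry and an independent random seed. Once I and the seeds are fixed, $x_1\sim\nu^{\otimes n}$, and $f_j(x_j)$ is a function of $x_1$ that ignores the positions in $I_j$. Apply (B2) and average. ∎

## 4. Stability in the 99% regime

Let $\|\theta\|$ be the distance from θ to ℤ. For a closed subgroup $A\le\mathbb R/\mathbb Z$ and $\psi:\Sigma^V\to A$, put $\partial\psi=\sum_\omega(-1)^{|\omega|}\psi(x^\omega)$. Define
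$$t_s(\psi)=1-\|e(\psi)\|^{2^{s+1}}_{s+1,\,1/(s+1)},\qquad d_s(\psi)=\min_P\mathbb E\|\psi-P\|^2,$$
where P ranges over A-valued functions of degree at most s. Note that $t_s(\psi)=\mathbb E(1-\cos2\pi\partial\psi)$ is within absolute constant factors of $\mathbb E\|\partial\psi\|^2$.

**Lemma 4.** $d_s(\psi)\le C\,t_s(\psi)$, where C depends only on $s,\nu,A$.

The case s = 1 is close to the product test of [HM]. The proof combines an analysis near polynomials with induction on dimension, in the spirit of [BKSSZ].

*Proof.* We induct on s. For s = 0, take the constant $P=\psi(y)$ for a suitable y. Let $s\ge1$, and write $d=d_s(\psi)$ and $t=t_s(\psi)$. Implied constants do not depend on V.

*Step 1: $d=O(t+d^{1+\kappa})$ for some $\kappa>0$.* Take an optimal P, and represent $\psi-P$ by $\theta:\Sigma^V\to[-1/2,1/2]$. Then $\partial\theta\equiv\partial\psi\pmod1$. Fix $0<\tau\le2^{-s-2}$, with $\tau<1/|A|$ if A is finite. Put
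$$B=\{|\theta|>\tau\},\qquad B'=\{|\theta|>2^{-s-2}\tau\}.$$
Then $\Pr[B']=O(d)$. If $x\in B$ and all other vertices of the box lie outside $B'$, then $\|\partial\psi\|\ge\tau/2$. Applying (3) to $B'$ and each pair $(x,x^\omega)$ with $\omega\neq0$ gives
$$\Pr[B]=O(t+d^{1+\kappa}).$$
For finite A we have $d\le\Pr[B]$, which completes this step.

If $A=\mathbb R/\mathbb Z$, then θ is orthogonal to real functions of degree at most s. Otherwise, adding its projection to P would decrease d. Averaging over y first therefore gives
$$\mathbb E(\partial\theta)^2\ge\mathbb E_I\Big\|\prod_i(1-E_{I_i})\theta\Big\|_2^2=\sum_S\|\theta^{=S}\|_2^2\Pr[S\text{ meets every }I_i]\ge\frac{d}{(s+1)^{s+1}}.$$
If no vertex lies in B, then $|\partial\theta|=\|\partial\psi\|$. So $\mathbb E(\partial\theta)^2=O(t+\Pr[B])$, as required.

It follows that there are constants $d_0,C_0>0$ such that
$$d\le d_0\ \Longrightarrow\ d\le C_0t.\tag4$$

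*Step 2: removing one coordinate.* Fix $v\in V$, and let $\psi_a$ be the restriction to $x_v=a$. By (B3), some a has $t_s(\psi_a)\le t$. Condition on $v\in I_{s+1}$ and shrink $I_{s+1}$ to $\{v\}$. By (B1), for every b,
$$1-\|e(\psi_b-\psi_a)\|^{2^s}_{s,\,1/(s+1)}\le(s+1)\alpha^{-2}t.$$

An s-fold difference at density 1/s is a sum of $2^s$ differences at density $1/(2s)$: split each direction randomly in half and telescope. Since $1/(2s)\le1/(s+1)$, (B1) gives $t_{s-1}(\psi_b-\psi_a)=O(t)$.

By induction, $\psi_b-\psi_a$ is within mean square distance $O(t)$ of some $Q_b$ of degree at most s−1. The function $x\mapsto Q_{x_v}(x_{V\setminus\{v\}})$ has degree at most s. Hence
$$d\le2d_s(\psi_a)+C_1t.\tag5$$

*Step 3.* Put $t_0=d_0/(2C_0+C_1)$. We show by induction on $|V|$ that $t\le t_0$ implies $d\le C_0t$. This is trivial for empty V. Otherwise the induction hypothesis applies to $\psi_a$, so (5) gives $d\le d_0$, and (4) gives the claim. If $t>t_0$, then $d\le1\le t/t_0$. ∎

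**Lemma 5.** Let X be an s-step nilspace and let $\varphi_j:\Sigma^{V_j}\to X$. Suppose that, for each $1\le m\le s+1$ and a random m-dimensional box with $I\sim1/m$, the distance from $(\varphi_j(x^\omega))_\omega$ to $C^m(X)$ tends to 0 in probability. Then there are polynomial maps $q_j$ with $\operatorname{dist}(\varphi_j,q_j)\to0$ in probability.

*Proof.* Induct on s, the case s = 0 being trivial. Approximate $\pi\varphi_j$ by polynomial maps into $X^-$, and lift these to polynomial maps $q'_j$ into X. By compactness, there are $\psi_j:\Sigma^{V_j}\to A$ with $\operatorname{dist}(\varphi_j,q'_j+\psi_j)\to0$ in probability.

On a random (s+1)-dimensional box, $q_j'$ gives a cube and $q'_j+\psi_j$ gives a configuration tending to the set of cubes. By (N2) and compactness, $\partial\psi_j\to0$ in probability.

The group A is a finite product of circles and finite cyclic groups. Lemma 4, applied to each factor, gives $P_j$ of degree at most s with $\psi_j-P_j\to0$ in probability. Take $q_j=q'_j+P_j$. ∎

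## 5. Nilsequences on random restrictions

Fix a nonprincipal ultrafilter on ℕ. From now on, an unadorned "lim" is the limit in n along it. Let $f_n:\Sigma^{V_n}\to\mathbb D$, where $\mathbb D$ is the closed unit disc.

The first lemma says that, at small densities, averaging over one random set has almost the same effect as averaging over two.

**Lemma 6.** Fix a continuous function Φ on $\mathbb D^{\{0,1\}^m}$, and evaluate it on $(f_n(x^\omega))_\omega$, where the box has directions $I_1,\dots,I_m$. If $(I_1,\dots,I_m,U,U')$ has positive densities, all at most δ, then
$$\lim\mathbb E\,|E_U\Phi-E_{U\cup U'}\Phi|^2\le o_{\delta\to0}(1),$$
uniformly in these densities.

*Proof.* By Stone–Weierstrass, we may assume $\Phi=\prod_\omega\mathcal C^{|\omega|}g_\omega(x^\omega)$, where each $g_\omega$ is a 1-bounded function of $f_n$. We combine the $g_\omega$ into a single function in order to use monotonicity.

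Let $H=(\mathbb Z/3\mathbb Z)^m$. Put $g(x,u)=g_u(x)$ for $u\in\{0,1\}^m\subseteq H$, and $g(x,u)=0$ for other u. For m+1 directions define
$$Q_I=\mathbb E_{x,y}\,\mathbb E_{u,h_1,\dots,h_{m+1}\in H}\prod_{\omega\in\{0,1\}^{m+1}}\mathcal C^{|\omega|}g(x^\omega,u+\omega\cdot h).$$
This is symmetric in the directions. It equals $\mathbb E|E_{I_{m+1}}\mathbb E_u\Delta|^2$, where Δ is the corresponding product over $\{0,1\}^m$.

Hence $Q(\beta_1,\dots,\beta_{m+1})=\lim\mathbb E_IQ_I$ is bounded and nonincreasing in each density. It therefore tends to its supremum as $\max_i\beta_i\to0$. By Pythagoras,
$$Q_{I_1,\dots,I_m,U}-Q_{I_1,\dots,I_m,U\cup U'}=\mathbb E|(E_U-E_{U\cup U'})\mathbb E_u\Delta|^2.$$
The limiting average of the left side is thus $o_{\delta\to0}(1)$.

With probability $3^{-m^2}$, the tuple $(h_1,\dots,h_m)$ is the standard basis of H. In that case only u = 0 contributes, and $\mathbb E_u\Delta=3^{-m}\Phi$. The lemma follows. ∎

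**Proposition 7.** Let $s\ge1$ and $\lim\|f_n\|_{s+1,\beta}>0$. There are $\delta\in(0,1)$, an s-step nilspace X and $F\in C(X)$ such that
$$\lim\ \mathbb E_{J\sim\delta,\,w}\ \sup_q|\langle(f_n)_{J,w},F\circ q\rangle|>0,\tag6$$
where q ranges over polynomial maps $\Sigma^J\to X$.

*Proof.* Decreasing β, assume it is rational. Put $2\varepsilon=\lim\|f_n\|_{s+1,\beta}^{2^{s+1}}$. Suppose (6) fails for all δ, X and F. By (N3), we can list pairs $(X_l,F_l)$ that include a dense set of continuous functions on each s-step nilspace.

*Environments.* For an integer $N\ge2$, choose $(J,K_1,\dots,K_N)\sim N^{-2}$, and choose x and y outside J. Call this data an *environment*. For finite $T\subset\mathbb N$, let $w^T\in\Sigma^{V_n\setminus J}$ equal y on $\bigcup_{i\in T\cap[N]}K_i$ and x elsewhere.

Let Ω be the product of copies of $\mathbb D$ indexed by the finite sets T. Define
$$Y:\Sigma^J\to\Omega,\qquad Y(z)=(f_n(z,w^T))_T .$$
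Recording these additional values of $f_n$ follows the treatment of cubic exchangeability in [CS].

For each $m\ge0$, fix a countable family of 1-bounded continuous functions on $\Omega^{\{0,1\}^m}$ with dense linear span. Choose them so that each depends only on the coordinates $T\subseteq[r]$, for some r. A *probe* is one such function Φ together with positive rational densities for sets $(I_1,\dots,I_m,U,U')$ inside J. We evaluate Φ on $(Y(x^\omega))_\omega$, for a random box in $\Sigma^J$ with directions $I_1,\dots,I_m$.

*Two estimates.* When the environment is also random, Φ is a continuous function of the values of $f_n$ on a box with directions $I_1,\dots,I_m,K_1,\dots,K_r$. All densities in $V_n$ are at most $N^{-2}$. Lemma 6 gives
$$\lim\mathbb E|E_U\Phi-E_{U\cup U'}\Phi|^2=o_{N\to\infty}(1).\tag7$$
For each $i>r$, it also gives $\lim\mathbb E|E_U\Phi-E_{K_i}\Phi|^2=o_{N\to\infty}(1)$, by comparing both terms with $E_{U\cup K_i}\Phi$.

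Let $\Phi^{(i)}$ be Φ with each coordinate T replaced by $T\cup\{i\}$. Put $\Phi_M=M^{-1}\sum_{i=r+1}^{r+M}\Phi^{(i)}$, which is a continuous function on $\Omega^{\{0,1\}^m}$.

Evaluating $\Phi^{(i)}$ replaces $x_{K_i}$ by $y_{K_i}$. Given everything except $y_{K_{r+1}},\dots,y_{K_{r+M}}$, the variables $\Phi^{(i)}$ are therefore independent, with means $E_{K_i}\Phi$. Hence
$$\lim\mathbb E|E_U\Phi-\Phi_M|^2\le1/M+o_{N\to\infty}(1).\tag8$$

*Choosing environments.* List the probes so that each appears infinitely often. Put $M_l=\lceil l^22^{l+2}/\varepsilon\rceil$. For each j, choose N large, then a suitable n, then one environment, so that the following hold with $h_j=(f_n)_{J,w^\emptyset}$. The norms in (b) and (c) are conditional on the environment.

- (a) $\|h_j\|_{s+1,\beta}^{2^{s+1}}\ge\varepsilon$.
- (b) For $l\le j$, the l-th probe has $\|E_U\Phi-E_{U\cup U'}\Phi\|_2\le1/j$.
- (c) For $l\le j$, the l-th probe has $\|E_U\Phi-\Phi_{M_l}\|_2\le1/l$.
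- (d) For $l\le j$, $\sup_q|\langle h_j,F_l\circ q\rangle|\le1/j$.

Such a choice exists. By (B3), condition (a) has probability at least $\varepsilon-o(1)$. By (8) and Markov's inequality, (c) fails with probability at most $\varepsilon/4+o(1)$. Conditions (b) and (d) fail with probability o(1), by (7) and by the assumed failure of (6).

Let $Y_j$ be the resulting map. Pass to a subsequence along which the law of $(Y_j(x^\omega))_\omega$ converges weakly, for every dimension and all positive rational densities.

*The limit does not depend on the densities.* Let c and c′ be the images under $Y_j$ of the two faces of a box that are opposite in its last direction U. For continuous Ψ,
$$\mathbb E\,\Psi(c)\Phi(c')=\mathbb E\,\Psi(c)\,E_U\Phi .$$
By (b), the limit is unchanged when U is enlarged to $U\cup U'$. By symmetry, the same holds for each direction. Any two density vectors can be compared through their coordinatewise minimum. Write $\lambda^m$ for the common limit in dimension m.

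*The limit is a cubic coupling.* Compose a random box with an injective cube morphism. After exchanging x and y on some of the $I_i$, the result is a random box whose directions are unions of old directions. This gives axiom 1. A single direction of density 1 gives axiom 2.

For axiom 3, let c be the image of the box with directions $I_1,\dots,I_m$. Let c′ and c″ be the images of its translates in directions U and U′. Only c′ involves $y_U$. So if the probe has index l, then (c) gives, for every continuous Ψ,
$$\Big|\int\big(\Phi(c')-\Phi_{M_l}(c)\big)\Psi(c,c'')\,d\lambda^{m+2}\Big|\le\frac1l\|\Psi\|_{L^2(\lambda^{m+2})}.$$
Thus $\mathbb E[\Phi(c')\mid c,c'']$ is within $1/l$ in $L^2$ of a function of c. Since l can be arbitrarily large, it is a function of c. So c′ and c″ are conditionally independent given c. Other pairs of adjacent faces follow by symmetry.

*Conclusion.* Let $u:\Omega\to\mathbb D$ be the coordinate $T=\emptyset$, so that $h_j=u\circ Y_j$. By (a), Theorem A applies and gives X, γ and F. By density, we may take $(X,F)$ from our list.

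Approximate γ in $\lambda^0$-measure by finite-valued maps $\gamma_i$ that are continuous $\lambda^0$-almost everywhere. Weak convergence is preserved under each $\gamma_i$. Hence, if $i(j)\to\infty$ slowly enough, the maps $\varphi_j=\gamma_{i(j)}\circ Y_j$ satisfy the hypothesis of Lemma 5, and
$$\langle h_j,F\circ\varphi_j\rangle\to\int u\,\overline{F\circ\gamma}\,d\lambda^0\ne0 .$$
Lemma 5 replaces $\varphi_j$ by polynomial maps without changing this limit. That contradicts (d). ∎

## 6. Symbols

We now isolate the top-degree part of a nilsequence. This adapts the symbols of Green, Tao and Ziegler [GTZ] to product spaces. Fix $s\ge1$.

We suppress n. An *internal* set, function or map is a sequence of such objects, one for each n, taken modulo the ultrafilter. Subsets of V, points of $\Sigma^V$ and functions on $\Sigma^V$ are internal. *Fixed* and *bounded* mean independent of n.

### Uniform and tame functions

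A bounded function b is *uniform* if $\lim\|b\|_{s,\beta}=0$ for every fixed $\beta\in(0,1/s]$. Note that the order here is s, not s+1.

A *test function at scale β* is an average of products $c_1\cdots c_s$ over a random choice of $(I,c_1,\dots,c_s)$. Here $I\sim\beta$, and each $c_i$ is 1-bounded and does not depend on $x_{I_i}$. Scales are always fixed. The constant 1 is a test function.

A bounded b is uniform exactly when $\lim\langle b,D\rangle=0$ for all test functions D. One direction is (B2). For the other, if b is 1-bounded, then $\|b\|^{2^s}_{s,\beta}=\langle b,D\rangle$ for the test function $D=\mathbb E_{I,y}\prod_{\omega\ne0}\mathcal C^{|\omega|+1}b(x^\omega)$. In particular, uniform functions form a vector space.

A bounded function h is *tame* if, for every $\eta>0$, there is a finite linear combination D of test functions, with fixed coefficients, such that $\lim\|h-D\|_2\le\eta$.

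The product of test functions at scales β and β′ is a test function at scale ββ′: use the sets $I_i\cap I'_i$. It follows that:

- tame functions form an algebra closed under conjugation;
- a uniform function times a tame function is uniform;
- a function h that is both uniform and tame has $\lim\|h\|_2=0$.

### The dichotomy

A *symbol* is a triple $\sigma=(X,\xi,q)$. Here X is a fixed s-step nilspace, ξ is a fixed character of its group A, and $q:\Sigma^V\to X$ is polynomial. A function $F\in C(X)$ has *frequency* ξ if $F(p+a)=\xi(a)F(p)$. The *sections* of σ are the functions $F\circ q$ with F fixed and of frequency ξ.

A *frame* is a finite family of sections $g_a$ with $\sum_a|g_a|^2=1$. Frames exist. Given $p\in X$, extend $p+a\mapsto\xi(a)$ continuously to X, and average over A against $\bar\xi$. This gives a function of frequency ξ that is nonzero at p. Take finitely many such functions with no common zero, and normalize. These functions depend only on $(X,\xi)$.

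**Lemma 8.** Let F and F′ have frequency ξ. Index the vertices of $c\in C^{s+1}(X)$ by $(\omega,i)\in\{0,1\}^s\times\{0,1\}$. Then $F(c(0,0))\overline{F'(c(0,1))}$ is a uniform limit of linear combinations of products
$$\prod_{\omega\ne0}\ \prod_{i=0,1}F_{\omega,i}(c(\omega,i)),\qquad F_{\omega,i}\in C(X).$$

*Proof.* Suppose two cubes agree at all vertices with $\omega\ne0$. Their projections to $X^-$ then agree everywhere, by (N1) applied to the faces i = 0 and i = 1. By (N2), the cubes differ at $(0,0)$ and at $(0,1)$ by the same element of A. So our function takes the same value on both.

By compactness, it is a continuous function of the vertices with $\omega\neq0$. Apply Stone–Weierstrass. ∎

**Lemma 9.** If one section of a symbol is not uniform, then all its sections are tame.

*Proof.* Let h be a non-uniform section and g any section, both scaled to be 1-bounded. By (B1), there is $c>0$ such that $m_\beta:=\lim\|h\|_{s,\beta}^{2^s}\ge c$ for all small β. Choose $(I_1,\dots,I_s)\sim\beta$, let $I_{s+1}$ be the rest of V, and put
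$$a(x)=\mathbb E_{I,y}\prod_{\omega\in\{0,1\}^s}\mathcal C^{|\omega|+1}h(x^{(\omega,1)}).$$
Then $\lim\mathbb Ea=m_\beta$.

For fixed I, the average over y depends only on the coordinates of x in $I_1\cup\dots\cup I_s$. With $u=a-\mathbb Ea$, this gives
$$\|u\|_2^2=\langle a,u\rangle\le\mathbb E_I\|E_{I_{s+1}}u\|_2\le\Big(\sum_{S\ne\emptyset}(s\beta)^{|S|}\|u^{=S}\|_2^2\Big)^{1/2}\le\sqrt{s\beta}\,\|u\|_2 .$$
So $\lim\|g-ga/m_\beta\|_2\le\sqrt{s\beta}/c$.

In the formula for $g(x)a(x)$, apply Lemma 8 to the factor $g(x)\overline{h(x^{(0,1)})}$. All remaining factors are evaluated at vertices with $\omega\ne0$, and a vertex with $\omega_i=1$ does not depend on $x_{I_i}$. Hence $ga$ is tame. Letting $\beta\to0$ shows that g is tame. ∎

Call a symbol *trivial* if it has a non-uniform section. By Lemma 9, this is equivalent to having a tame frame. It is also equivalent to the following condition on any chosen frame:
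$$\max_a\|g_a\|_{s,1/l}\ge1/l\quad\text{for some fixed integer } l\ge s.\tag9$$

### The group of symbols

Define $-\sigma=(X,\bar\xi,q)$ and $\sigma+\sigma'=(X\times X',\xi\otimes\xi',(q,q'))$. Products of frames are frames, so sums of trivial symbols are trivial. The symbol $\sigma-\sigma$ is trivial, because $\sum_a g_a\bar g_a=1$ is a section.

If $\sigma+\tau$ and τ are trivial, then so is σ. Indeed, for a section g of σ and a frame $(h_a)$ of τ, the function $g=\sum_a(gh_a)\bar h_a$ is tame.

Identifying symbols whose difference is trivial therefore gives an abelian group $\mathcal S$. Equalities of symbols below are equalities in $\mathcal S$.

Let $\sigma[J,w]$ be σ with q replaced by $x\mapsto q(x_J,w)$. Its sections are the restrictions $g_{J,w}$ of the sections of σ.

**Lemma 10.**

1. The class $r_J\sigma$ of $\sigma[J,w]$ does not depend on w. The maps $r_J$ are endomorphisms of $\mathcal S$, and $r_Jr_{J'}=r_{J\cap J'}$.
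2. If $|V\setminus J|$ is bounded, then $r_J=1$.
3. If $B_1,\dots,B_{s+1}$ are disjoint, then $\prod_i(1-r_{V\setminus B_i})=0$.

*Proof.* (1) Choose $I_1,\dots,I_s$ at random. Apply Lemma 8 to the box formed from $(x_J,w)$ and $(y_J,w')$, with directions $I_1\cap J,\dots,I_s\cap J,V\setminus J$. It shows that $g_{J,w}\overline{g'_{J,w'}}$ is tame for all sections g, g′ of σ. So $\sigma[J,w]-\sigma[J,w']$ has a tame frame.

By (B3), a non-uniform section has a non-uniform restriction to J for some w. So $r_J$ preserves triviality. The remaining assertions follow from the definitions.

(2) The symbol $\tau=\sigma-r_J\sigma$ satisfies $r_J\tau=0$. So some section g of τ has a non-uniform restriction $g_{J,w}$. By positivity in (B1),
$$\|g\|_{s,\beta}^{2^s}\ge\big((1-s\beta)\alpha\big)^{|V\setminus J|}\,\|g_{J,w}\|_{s,\beta}^{2^s}.$$
Taking β small shows that $\tau=0$.

(3) Fix y, and form boxes with directions $B_i$. Applying the operator to σ gives a symbol with a frame of functions
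$$x\mapsto\prod_\omega\mathcal C^{|\omega|}F_\omega(q(x^\omega)),$$
where each $F_\omega$ has frequency ξ. By (N2), such a product is a continuous function of the projected cube $(\pi q(x^\omega))_\omega$.

By Stone–Weierstrass, it suffices to show that $x\mapsto F'(\pi q(x^\omega))$ is tame for each $F'\in C(X^-)$. This function is a section of a symbol with trivial character. That symbol has the section 1, so Lemma 9 applies. ∎

From now on, probabilities are *Loeb probabilities*. An internal event has probability $\lim\Pr_n$, and this extends to a countably additive measure on the σ-algebra generated by internal events. Measurable events can be approximated from inside by internal ones. Fubini's theorem holds, also for internal conditional distributions. By (9), triviality in an internal family of symbols with fixed $(X,\xi)$ is a countable increasing union of internal events.

**Lemma 11.** Let J contain the elements of V independently, each with probability at least a fixed $\delta>0$. If $\sigma\ne0$, then $r_J\sigma\ne0$ almost surely.

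*Proof.* By passing to a random subset of J and using Lemma 10(1), we may assume $J\sim\delta$. Every member g of a frame of σ is uniform. By (B3), $\lim\mathbb E_{J,w}\|g_{J,w}\|_{s,1/l}^{2^s}=0$ for each l. So (9) almost surely fails for $\sigma[J,w]$. ∎

## 7. Gluing

We need two facts about finite product spaces. They are forms of one-sided concentration [Tal] and reverse hypercontractivity [MOS]. We include short proofs by sequential coupling.

**Lemma 12.**

1. Let $\mathcal H$ be a family of sets with $\Pr_{J\sim\delta}[\mathcal H]=\eta>0$. If $B\sim\delta'$ with $\delta'\le\delta/2$, then $\mathbb E\min_{J\in\mathcal H}|B\setminus J|\le2\delta^{-2}\log(1/\eta)$.
2. Let the pairs $(x_v,z_v)$ be independent, with laws from a fixed finite list of fully supported distributions on $\Sigma^2$. There is $C\geq 1$, depending only on the list, such that for all sets $B,B'$,
$$\Pr[x\in B,\ z\in B']\ge(\Pr[x\in B]\Pr[z\in B'])^C .$$

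*Proof.* (1) Sample J conditioned on $\mathcal H$, one element at a time. Let $p_v$ be the conditional probability of including v. The chain rule gives $\sum_v\mathbb E\,\mathrm{KL}(p_v\|\delta)=\log(1/\eta)$.

Decide whether $v\in B$ and whether $v\in J$ using the same uniform random number. The conditional probability that $v\in B\setminus J$ is $(\delta'-p_v)_+\le 1[p_v<\delta/2]$. By Pinsker's inequality, this is at most $2\delta^{-2}\mathrm{KL}(p_v\|\delta)$. Sum over v.

(2) Let κ be in the list, with marginals κ′ and κ″. Any distributions p′ and p″ on Σ have a coupling p with
$$\mathrm{KL}(p\|\kappa)\le C\big(\mathrm{KL}(p'\|\kappa')+\mathrm{KL}(p''\|\kappa'')\big).$$
To see this, take $p=\kappa+(p'-\kappa')\otimes\kappa''+\kappa'\otimes(p''-\kappa'')$ if this is nonnegative, and use $\mathrm{KL}\le\chi^2$ and Pinsker's inequality. Otherwise the sum on the right is bounded below, and any coupling works.

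Use these couplings one coordinate at a time to couple x conditioned on B with z conditioned on B′. By the chain rule, the resulting law has divergence at most $-C\log(\Pr[x\in B]\Pr[z\in B'])$ from the original joint law. It is supported on $B\times B'$, so its divergence is at least $-\log\Pr[x\in B,z\in B']$. ∎

The next proposition is a higher-degree counterpart of the restriction inverse theorems of [BKM, BKLM6].

**Proposition 13.** Suppose a 1-bounded function f satisfies (6). Then there is a 1-bounded section g of a symbol such that $f\bar g$ is not uniform.

*Proof.* Finite sums of functions having a frequency are dense in $C(X)$. So we may assume that F in (6) is 1-bounded and has frequency ξ.

Choose internally polynomial maps $q_{J,x}:\Sigma^J\to X$, depending only on J and $x_{V\setminus J}$, that nearly attain the supremum. For some fixed $c>0$, the pairs $(J,x)$ satisfying
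$$|\langle f_{J,x_{V\setminus J}},F\circ q_{J,x}\rangle|\ge c$$
have positive probability. Call these pairs *good*. Regard $\sigma_{J,x}=(X,\xi,q_{J,x})$ as a symbol on $\Sigma^V$, so that $r_J\sigma_{J,x}=\sigma_{J,x}$.

**Step 1: local symbols often agree.** Put $\psi_J(x)=\zeta_{J,x}F(q_{J,x}(x_J))$, where $\zeta_{J,x}$ depends only on J and $x_{V\setminus J}$. Take ζ to be zero on pairs that are not good, and a suitable phase on good pairs. Then $\lim\langle f,\mathbb E_J\psi_J\rangle>0$. By Cauchy–Schwarz,
$$\lim\mathbb E_{J,J'}\langle\psi_J,\psi_{J'}\rangle>0$$
for independent $J,J'\sim\delta$.

Fix J, J′ and x outside $J\cap J'$. Then $\psi_J\overline{\psi_{J'}}$ is a constant times a section of the corresponding restriction of $\sigma_{J,x}-\sigma_{J',x}$. A function with non-negligible mean is not uniform. So, with positive probability over $(x,J,J')$, both pairs are good and
$$r_{J\cap J'}(\sigma_{J,x}-\sigma_{J',x})=0.$$
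In this case, say that J and J′ *agree at x*.

**Step 2: gluing for a fixed x.** Fix x at which agreement has positive probability. Such x have positive measure.

For independent $J,J',J_0\sim\delta$, almost surely the following holds: if J and J′ both agree with $J_0$, then they agree with each other. Indeed, the hypothesis implies that $r_{J_0}$ kills $r_{J\cap J'}(\sigma_{J,x}-\sigma_{J',x})$, so Lemma 11 applies.

By Fubini, we can fix $J_0$ so that the family $\mathcal H$ of sets agreeing with it has positive measure, and almost all pairs in $\mathcal H$ agree. Choose an internal $\mathcal H'\subseteq\mathcal H$ of positive measure, each member of which agrees with almost every member of $\mathcal H$.

Let $t=\lceil2s/\delta\rceil$. Partition V uniformly at random into $B_1,\dots,B_t$, and write $B_T=\bigcup_{i\in T}B_i$. Apply Lemma 12(1) for each n. It gives a partition and sets $J_T\in\mathcal H'$ such that $|B_T\setminus J_T|$ is bounded for every $T\subseteq[t]$ with $|T|\le s$. Put
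$$e_T=r_{B_T}\prod_{i\in T}(1-r_{V\setminus B_i}).$$
Expanding $\prod_i\big(r_{V\setminus B_i}+(1-r_{V\setminus B_i})\big)$ and using Lemma 10(3) gives $\sum_{|T|\le s}e_T=1$. Lemma 10(2) gives $r_{B_T}r_{J_T}=r_{B_T}$, and hence $e_Tr_{J_T}=e_T$. Define
$$\sigma(x)=\sum_{|T|\le s}e_T\,\sigma_{J_T,x}.$$

Almost every $J\in\mathcal H$ agrees with all the $J_T$, which means that $r_J\sigma_{J_T,x}=r_{J_T}\sigma_{J,x}$. For such J,
$$r_J\sigma(x)=\sum_{|T|\le s}e_Tr_{J_T}\sigma_{J,x}=\sigma_{J,x}.\tag{10}$$

We next make $\sigma(x)$ depend internally on x. Expanding its definition gives a symbol $(X',\xi',q')$, where $(X',\xi')$ depends only on $X,\xi,s,t$.

Let $W_l$ be the set of x for which some symbol $\sigma'$ of this type has the following property: with probability at least $1/l$ over J, the pair $(J,x)$ is good and (9) holds at level l for $r_J\sigma'-\sigma_{J,x}$. Here we represent $r_J$ by substituting a fixed letter outside J, and we use a fixed frame. Each $W_l$ is internal, and we have shown that their union has positive measure.

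Fix l such that $W=W_l$ has positive measure, and choose witnesses $\sigma(x)$ internally for $x\in W$. We obtain an internal set $\mathcal E$ of good pairs $(J,x)$ with $x\in W$, all satisfying $r_J\sigma(x)=\sigma_{J,x}$. For each $x\in W$ we have $\Pr_J[(J,x)\in\mathcal E]\ge1/l$.

**Step 3: removing the dependence on x.** Write $x\approx x'$ if both points lie in W and $\sigma(x)=\sigma(x')$. This relation is symmetric and transitive. Let $p(\rho)$ be its probability for a ρ-correlated pair.

Choose $(J,x)$, and obtain x′ by resampling $x_J$. By Cauchy–Schwarz, both $(J,x)$ and $(J,x')$ lie in $\mathcal E$ with positive probability. Since $\sigma_{J,x}=\sigma_{J,x'}$, we then have $r_J(\sigma(x)-\sigma(x'))=0$.

Conditionally on $(x,x')$, the set J contains elements independently, each with probability at least δα. Lemma 11 therefore gives $p(1-\delta)>0$. Transitivity and Cauchy–Schwarz give $p(\rho^2)\ge p(\rho)^2$. So $p(\rho)>0$ for some $\rho<1/2$. Choose an internal relation R, contained in ≈, that has positive probability for ρ-correlated pairs.

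Now let x and z be independent. Let each $y_v$ equal $x_v$ with probability ρ, equal $z_v$ with probability ρ, and be freshly sampled otherwise. Both $(x,y)$ and $(z,y)$ are ρ-correlated. Conditionally on y, Lemma 12(2) applies to $(x,z)$. With Jensen's inequality it gives
$$\Pr[xRy,\ zRy]\ge\mathbb E_y\Pr[xRy\mid y]^{2C}\ge\Pr[xRy]^{2C}>0.$$
Thus $x\approx z$ with positive probability for independent x and z. By Fubini, there is a single symbol $\sigma^*$ such that $\sigma(x)=\sigma^*$ on a subset of W of positive measure.

**Step 4: lowering the order.** Let $(g_a)$ be a frame of $\sigma^*$. With positive probability, $(J,x)$ is good and $r_J\sigma^*=\sigma_{J,x}$. For such a pair, put $w=x_{V\setminus J}$ and $h=F\circ q_{J,x}$. Then
$$f_{J,w}\,\bar h=\sum_a(f\bar g_a)_{J,w}\cdot\big((g_a)_{J,w}\,\bar h\big).$$

The left side has mean at least c in absolute value, so it is not uniform. Each $(g_a)_{J,w}\bar h$ is a section of a trivial symbol, so it is tame. Hence some $(f\bar g_a)_{J,w}$ is not uniform.

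By countable additivity, there are fixed a and β′ with $\lim\mathbb E_{J,w}\|(f\bar g_a)_{J,w}\|^{2^s}_{s,\beta'}>0$. By (B3), $f\bar g_a$ is not uniform. ∎

## 8. Proofs of the main theorems, and complements

### Proof of Theorems 1 and 2

We first prove a limiting statement by induction on s.

*If f is 1-bounded and $\lim\|f\|_{s+1,\beta}>0$, then $\lim|\langle f,L\cdot F\circ q\rangle|>0$ for some fixed s-step nilspace X, fixed 1-bounded $F\in C(X)$, polynomial map q, and L of bounded degree with $\|L\|_2\le1$.*

For s = 0, we have $\|f\|_{1,\beta}^2=\sum_S(1-\beta)^{|S|}\|f^{=S}\|_2^2$. Take $L=\sum_{|S|\le d}f^{=S}$ for a large fixed d.

For $s\ge1$, Propositions 7 and 13 give a 1-bounded section g with $\lim\|f\bar g\|_{s,\beta'}>0$ for some β′. Apply the induction hypothesis to $f\bar g$, and take the product of the two nilspaces. This proves the statement.

Now list pairs $(X_l,F_l)$ that include a dense subset of the unit ball of $C(X)$ for each s-step nilspace X. Given $\nu,s,\beta,\varepsilon$, there is an integer M with the following property: every 1-bounded f with $\|f\|_{s+1,\beta}\ge\varepsilon$ has correlation at least $1/M$ with some $L\cdot F_l\circ q$, where $l\le M$, $\deg L\le M$ and $\|L\|_2\le1$. Otherwise, counterexamples for $M=1,2,\dots$ would contradict the limiting statement.

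By (N4), choose a filtered nilmanifold of degree s that maps onto $X_1\times\dots\times X_M$. Pull back $F_1,\dots,F_M$ to it. Extend q by constants in the other factors, and lift its defining cube. This proves Theorem 2. With Proposition 3, it proves Theorem 1. ∎

### The converse

**Proposition 14.** Fix a filtered nilmanifold of degree s, a 1-bounded continuous function F on it, numbers d and $c>0$, and $0<\beta\le1/(s+1)$ with $\beta<1$. There is $\varepsilon>0$ such that the following holds.

Suppose f is 1-bounded and $|\langle f,L\cdot F(g\Gamma)\rangle|\ge c$, with L and g as in Theorem 1. Then there are 1-bounded functions $f_\omega$ with
$$\Big|\mathbb E_{I\sim\beta,\,x,y}\ f(x)\prod_{0\ne\omega\in\{0,1\}^{s+1}}f_\omega(x^\omega)\Big|\ge\varepsilon.$$
In particular, $\|f\|_{s+1,\beta}\ge\varepsilon$.

*Proof.* Put $\psi=F(g\Gamma)$ and $u=f\bar\psi$. The part of u of degree at most d has norm at least c. Hence
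$$\mathbb E\,f(x)\,\overline{\psi(x)}\,\overline{u(x^{(1,0,\dots,0)})}=\|u\|_{1,\beta}^2\ge(1-\beta)^dc^2.$$

By (N1) and Stone–Weierstrass, $\overline{\psi(x)}$ is approximated on all boxes by a linear combination of products of 1-bounded functions of the other vertices. The error and the coefficients do not depend on n or g. Substitute this approximation and select one term. The last assertion follows from (B2). ∎

The one-coordinate law of a random box is pairwise-connected, since any two of its vertices have full joint support. So every function $L\cdot F(g\Gamma)$ is an obstruction for some pairwise-connected distribution.

### The degree k−2 is optimal

Let $s=k-2\ge1$, and let μ be uniform on k-term progressions in $\mathbb F_p$ for a prime $p\ge k$. Let P be a sum of $n/s$ multilinear monomials of degree s on disjoint sets of variables. The functions
$$f_j=e\Big((-1)^{j-1}\tbinom{k-1}{j-1}P/p\Big)$$
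have k-wise correlation 1, since the (k−1)-st differences of P vanish.

The box norm factors over the monomials, so $\|f_1\|_{s,\beta}^{2^s}=\theta^{n/s}$ for some $\theta=\theta(p,s,\beta)<1$. By Proposition 14, the conclusion of Theorem 1 fails with degree k−3.

### A decomposition theorem

For μ as in Theorem 1, let $\|h\|_\mu$ be the supremum of $|\mathbb E\,h(x_1)f_2(x_2)\cdots f_k(x_k)|$ over 1-bounded $f_2,\dots,f_k$.

**Corollary 15.** For every $\eta\in(0,1)$ there is M, independent of n, such that every 1-bounded $f:\Sigma_1^n\to\mathbb C$ can be written as
$$f=\sum_i a_i\,L_i\cdot F_i(g_i\Gamma)+h,\qquad\sum_i|a_i|\le M,\qquad\|h\|_\mu<\eta.$$
The structured terms are those of Theorem 1 with $\varepsilon=\eta^2$.

*Proof.* Let c be the constant of Theorem 1 for $\varepsilon=\eta^2$, and put $M=1/c$. Suppose there is no such decomposition. Convex separation gives φ such that $|\langle f,\varphi\rangle|\ge1$, while $|\langle\psi,\varphi\rangle|\le c$ for every structured term ψ and $|\langle h,\varphi\rangle|\le\|h\|_\mu/\eta$ for every h.

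Since $\|h\|_\mu\le\|h\|_1$, the function ηφ is 1-bounded. Also $1\le\|\varphi\|_2^2\le\|\varphi\|_\mu/\eta$, so $\|\eta\varphi\|_\mu\ge\eta^2$. Theorem 1 applied to ηφ gives $c\le\eta c$, a contradiction. ∎
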